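\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{parskip}
\usepackage[round]{natbib}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Leb}{\textnormal{Leb}}
\newcommand{\argmax}{\operatorname*{argmax}}

\title{Noisy Rational Expectations Equilibrium in Large Markets with Wealth Effects}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that noisy rational expectations equilibria exist in large asset markets with dispersed information and wealth effects. In the model of Hellwig and Admati, we allow for any number of assets, heterogeneous preferences that include constant relative risk aversion, smooth non-Gaussian signals, and any joint density of payoffs and supply. No genericity assumption is made, and markets clear exactly in every state. A second existence theorem covers payoffs with residual risk. Our price functions are irregular and can be taken arbitrarily close to fully revealing, whatever the amount of noise. Two examples show that neither can the density be dispensed with, nor can a continuous price function be guaranteed.
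\end{abstract}

\section{Introduction}

A market price tells traders what they can afford, and it tells them something about what others know. In a rational expectations equilibrium, the price must clear the market for traders who correctly infer from it whatever it reveals. What a price function reveals does not vary continuously with the function, so the usual fixed point arguments are unavailable, and equilibria can fail to exist \citep{Kreps1977}. Financial economics has mostly worked around this difficulty by making the supply of assets random and choosing functional forms for which an equilibrium can be written down. With constant absolute risk aversion (CARA) and normal distributions, \citet{GS1980}, \citet{Hellwig1980}, and \citet{Admati1985} found equilibria in which prices are linear in fundamentals and supply.

Whether markets with dispersed information have an equilibrium once these functional forms are dropped has remained open. \citet{BreonDrish2015} and \citet*{CYZ2022} relax normality but keep CARA utility, and \citet{BV2003} work with risk neutral traders who face position limits. In such models, market clearing reveals a statistic of the state that can be identified before the equilibrium is known. With wealth effects and dispersed signals, there is in general no such statistic. The level sets of the price function determine beliefs, and beliefs determine the level sets. Work on general preferences has therefore relied on numerical methods \citep{BJ2000}, on approximations for small risks \citep{Peress2004}, or on individual signals being infinitesimally informative \citep{AG2023}. \citet*{AHT2024} characterize prices for general preferences, taking a suitably monotone equilibrium as given. We know of no theorem that provides an equilibrium for general payoff distributions even when there is one asset, signal errors are normal, and all traders have logarithmic utility.

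We give a general existence theorem. Theorem \ref{main} concerns the large market of Hellwig and Admati, with any number of assets. Traders may differ in their preferences and in their signals, and we impose only smoothness and growth conditions on these. Payoffs and supply may have any joint density. For every such economy and every $\epsilon>0$, there is an equilibrium that clears markets in every state and in which the price is always within $\epsilon$ of the payoff. Theorem \ref{residual} allows for risk that remains after all signals are pooled. There, an equilibrium exists whenever the economy with a publicly known fundamental has an interior equilibrium whose demand responds to the fundamental.

The proofs use no fixed point argument on price functions. We call a finite set of states, together with probabilities and a price, a pool if that price clears the market in each of the states when traders are told only that one of them has occurred. Pools of nearby states are easy to find. The hard part is to partition the state space into pools so that the probabilities are the true conditional probabilities and no two pools have the same price. We first work with distributions over pools, for which consistency with the prior is a linear condition. Theorem \ref{pooling} then turns sufficiently diffuse approximate solutions of the linear problem into an exact partition.

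Our price functions are Borel measurable, but we obtain no further regularity. At this level of generality, that cannot be helped. We give an economy that satisfies the assumptions of Theorem \ref{main} and has neither an equilibrium with a continuous price function that clears every state nor one with strictly decreasing demand. We also give an economy with a binary payoff that has no equilibrium at all.\bigskip

The closest precedent for our results lies in general equilibrium theory. \citet{Radner1979} and \citet{Allen1981} prove the generic existence of fully revealing equilibria when there is little private information relative to the number of prices. For the opposite case, \citet{Jordan1982} shows that a residual set of environments has equilibria that are arbitrarily close to fully revealing. The idea of obtaining equilibria from discontinuous price functions that confound a few nearby states is his. A result for a residual set does not say whether any particular economy has an equilibrium. Our theorems, which concern a different model, apply to every economy satisfying explicit conditions. \citet{AS1982} and \citet{Allen1985} obtain existence with noise by relaxing exact inference or exact market clearing, and \citet{DM1997} allow prices to be random given the state. We make none of these relaxations.

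In CARA-normal markets, \citet{PV2016} construct discontinuous equilibria that are almost fully revealing. \citet[Section H.4]{Sonntag2026} extends their construction to the economy of \citet{CYZ2022}. Both start from a known continuous equilibrium, which we do not have. \citet{Malamud2015} obtains full revelation without CARA utility when a complete set of options is traded, and \citet{Breugem2026} computes partially revealing equilibria with wealth effects in a market without noise.

Several of our tools are adapted from elsewhere. Randomizing over fine partitions is in the spirit of the approximate purification of \citet*{AKRRW1983}. Our diffuseness condition is a continuous analog of the small codegree condition for hypergraph matchings in \citet{PS1989}. Passing from approximate to exact solutions by Baire's theorem goes back to \citet{Cellina1980}. That traders facing small risks behave like CARA traders is the basis of the approximation of \citet{Peress2004}; we use it to construct exact equilibria.

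\section{Preliminaries}

All sets and functions are Borel. For a finite signed measure $m$, we write $\|m\|$ for its total variation norm, $m^+$ for its positive part, $g_\#m$ for its image under a map $g$, and $g\cdot m$ for the measure with density $g$. Lebesgue measure is denoted by $\Leb$. If $K$ is Polish, so is the space $\Delta(K)$ of probability measures on $K$ under weak convergence.

We use three facts about standard Borel spaces; see \citet[Theorem 13.11, Corollary 15.2, and Theorem 15.6]{Kechris1995}. First, given finitely many Borel maps from such a space to Polish spaces, the space has a Polish topology that generates its $\sigma$-algebra and makes the maps continuous.\footnote{\citet*[Remark 1]{BGRW2025} use the same change of topology for large games. As in their paper and in \citet{MasColell1984}, we describe a large population by a distribution and not by a set of individuals.} Second, a Borel injection between standard Borel spaces has a Borel image and a Borel inverse. Third, every standard Borel space has a Borel injection into every uncountable one.

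\section{Large noisy markets}

There are $L\geq1$ risky assets and a safe asset with zero return. A \emph{state} $\omega=(\theta,z)$ consists of a \emph{fundamental} $\theta\in\R^d$ and a \emph{supply} $z\in\R^L$. The states form an open set $\Omega\subseteq\R^d\times\R^L$, whose projection on $\R^d$ we call $\Theta$. There is a common prior $\rho\in\Delta(\Omega)$. We assume that $\rho$ has a density with respect to Lebesgue measure. The fundamental and the supply need not be independent.

Each trader has a \emph{characteristic} $c$ in a standard Borel space $C$, and characteristics have population distribution $\nu$. Given the state, a trader with characteristic $c$ receives a signal $s$ with density $f_c(s|\theta)$ with respect to a $\sigma$-finite measure $\mathrm ds$ on a standard Borel space. We call $t=(c,s)$ the trader's \emph{type} and write $f(t|\theta)=f_c(s|\theta)$ and $\mathrm dt=\nu(\mathrm dc)\,\mathrm ds$. The population distribution of types at the fundamental $\theta$ is $f(t|\theta)\dd t$. We assume that $f$ is strictly positive and continuous in $\theta$. A trader who buys the portfolio $x\in\R^L$ at the price $p\in\R^L$ gets utility $U_c(x,p,\theta)\in[-\infty,\infty)$.

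An \emph{equilibrium} consists of a price function $P:\Omega\to\R^L$, beliefs $p\mapsto\mu_p\in\Delta(\Omega)$, and a demand function $X(t,p)$ with the following properties. The beliefs are a regular conditional distribution of $\omega$ given $P$ under $\rho$. For $\rho$-almost every $\omega=(\theta,z)$, the price $p=P(\omega)$ satisfies
\begin{equation}\label{opt}
X(t,p)\in\argmax_{x\in\R^L}\int U_c(x,p,\theta')f(t|\theta')\,\mu_p(\mathrm d\theta',\mathrm dz')\quad\text{for all }t=(c,s)
\end{equation}
and
\begin{equation}\label{clear}
\int X(t,p)f(t|\theta)\dd t=z.
\end{equation}
The factor $f(t|\theta')$ in \eqref{opt} is the trader's updating on their own signal. The equilibrium \emph{clears everywhere} if \eqref{opt} and \eqref{clear} hold at every $\omega\in\Omega$.

\section{Pools}

Fix $N\geq2$. A \emph{pool} consists of a price $p$, states $\omega_i=(\theta_i,z_i)\in\Omega$ and positive weights $\lambda_i$ for $i=1,\ldots,N$ with $\sum_i\lambda_i=1$, and portfolios $x(t)$, such that
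\[x(t)\in\argmax_{x}\sum_i\lambda_if(t|\theta_i)U_c(x,p,\theta_i)\quad\text{and}\quad\int x(t)f(t|\theta_i)\dd t=z_i\]
for all $t$ and all $i$. A \emph{family of pools} is a standard Borel space $K$ with a pool assigned to each $k\in K$. We require that $p(k)$, $\omega_i(k)$, $\lambda_i(k)$, and $x(t,k)$ be Borel functions and that all weights be at least some $\eta>0$.

The \emph{load} of a finite measure $Q$ on $K$ is the measure
\[\Lambda(Q)=\sum_{i=1}^N(\omega_i)_\#(\lambda_i\cdot Q)\]
on $\Omega$. It has the same total mass as $Q$. If $Q$ is a probability measure, the load is the distribution of the state when one draws a pool from $Q$ and then a state according to its weights. A measure with load $\rho$ is an equilibrium in a weak sense: the price may be random given the state, and traders are told the pool along with the price. To remove both defects, call $K_0\subseteq K$ \emph{separated} if $p$ is injective on $K_0$ and $(k,i)\mapsto\omega_i(k)$ is injective on $K_0\times\{1,\ldots,N\}$.

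\begin{lemma}\label{toeq}
Let $Q$ have load $\rho$ and be concentrated on a separated set $K_0$. Then there is an equilibrium with $P(\omega_i(k))=p(k)$ and $\mu_{p(k)}=\sum_i\lambda_i(k)\delta_{\omega_i(k)}$ for all $k\in K_0$. It clears everywhere if every state belongs to a pool in $K_0$.
\end{lemma}

A finite measure on $K$ is \emph{diffuse} if, for all $i\neq j$, the conditional distributions of $p$ and of $\omega_j$ given $\omega_i$ are almost surely atomless. Each state then leaves a continuum of possibilities for its price and for its partners. Diffuseness is inherited by absolutely continuous measures and by countable sums of finite mass, since the new conditional distributions are, respectively, absolutely continuous with respect to the old ones and mixtures of them.

\begin{theorem}\label{pooling}
Suppose that every measure $r$ with $0\leq r\leq\rho$ is a limit in total variation of loads of diffuse measures on $K$. Then some measure with load $\rho$ is concentrated on a separated set.
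\end{theorem}

The idea is to divide the pools into many small groups and to reserve finely interlaced sets of states and of prices for the different groups. Diffuseness guarantees that this hardly changes the load, and the hypothesis lets us repair the change. The proof makes no use of optimality or market clearing, which are built into the family $K$.

\section{Existence of equilibrium}

We now let the fundamental be the vector of asset payoffs, as in \citet{Hellwig1980} and \citet{Admati1985}. So $d=L$ and
\[U_c(x,p,\theta)=u_c\big(x\cdot(\theta-p)\big).\]
We make the following assumptions, in which $\kappa\geq0$ is a constant and $c\mapsto\tau_c$ is a positive function.

\begin{itemize}
\item[(i)] The function $u_c$ is twice continuously differentiable with $u_c'>0>u_c''$ on an interval $(-W_c,\infty)$, where $0<W_c\leq\infty$, and equals $-\infty$ elsewhere. We have $u_c'(w)\to\infty$ as $w\downarrow-W_c$. Risk tolerance $T_c=-u_c'/u_c''$ satisfies
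\[T_c(w)\leq\tau_c+\kappa\max\{w,0\}.\]
\item[(ii)] The function $f(t|\cdot)$ is continuously differentiable. Every point of $\Theta$ has a neighborhood $O$ such that, with $\bar f(t)=\sup_Of(t|\cdot)$ and $\sigma(t)=\sup_O|\nabla\log f(t|\cdot)|$,
\[\int\tau_c\big(1+\sigma(t)\big)\bar f(t)\dd t<\infty.\]
\end{itemize}

Assumption (i) holds for CARA utility. It holds for constant relative risk aversion $\gamma_c$ and wealth $W_c$ if $\gamma_c$ is bounded away from zero, since then $T_c(w)=(W_c+w)/\gamma_c$. If $\int\tau_c\dd\nu<\infty$, then (ii) holds for signals with normal errors of uniformly bounded precision. Some traders may be entirely uninformed.

\begin{theorem}\label{main}
Under (i) and (ii), there exists for every $\epsilon>0$ an equilibrium that clears everywhere and satisfies $|P(\theta,z)-\theta|<\epsilon$ in every state. Each price that occurs does so in exactly $L+1$ states, and the belief at that price is supported on these states.
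\end{theorem}

The pools in the proof have payoffs at the vertices of a small simplex that contains the price. Markets are complete within such a pool, and traders are willing to hold any supply when the weights are close to the risk neutral probabilities. The price can be moved freely within the simplex, and this is where diffuseness comes from.

\begin{remark}
Private signals continue to drive trade in these equilibria. The proof shows that, as the simplex shrinks, a trader's position approaches
\[T_c(0)\big(z/\bar\tau+\nabla\log f(t|\theta)\big),\qquad\text{where }\bar\tau=\int T_c(0)\dd\nu.\]
\end{remark}

\section{Residual risk}

In many applications, the fundamental only determines the distribution of payoffs. We now allow for any $d$ and for general functions $U_c$ that are concave in $x$, and we drop (i) and (ii). We assume in this section that $C$ is finite. Signals are subject only to the standing assumptions of positivity and continuity.

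Call $(\theta,p)\in\Theta\times\R^L$ \emph{regular} if, for each $c$, the function $U_c(\cdot,p,\theta)$ has a maximizer $\bar x_c(\theta,p)$ such that $U_c$ is twice continuously differentiable in all its arguments near $(\bar x_c(\theta,p),p,\theta)$, with a negative definite Hessian in $x$. By the implicit function theorem and concavity, the regular pairs form an open set on which
\[\Phi(\theta,p)=\sum_c\nu(c)\,\bar x_c(\theta,p)\]
is continuously differentiable. This is aggregate demand when the fundamental is publicly known.

\begin{theorem}\label{residual}
Suppose that for $\rho$-almost every $(\theta,z)$ there is a price $p$ such that $(\theta,p)$ is regular, $\Phi(\theta,p)=z$, and $D_\theta\Phi(\theta,p)\neq0$. Then there exists for every $\epsilon>0$ an equilibrium in which almost every belief is supported on two states less than $\epsilon$ apart. If $d=L$ and each $U_c$ depends on $(p,\theta)$ only through $\theta-p$, the condition $D_\theta\Phi\neq0$ can be dropped.
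\end{theorem}

The last sentence applies when the payoff is the sum of $\theta$ and an independent shock. For a different case, let one asset pay $1$ with probability $\theta\in(0,1)$ and $0$ otherwise, and let traders have logarithmic utility with average wealth $W$. Then $\Phi(\theta,p)=W(\theta-p)/(p(1-p))$ for $p\in(0,1)$. This function takes every real value as $p$ varies and has a positive derivative in $\theta$. So an equilibrium exists for every prior density.

\section{Example: A binary payoff}\label{binary}

Our two examples delimit Theorem \ref{main}. They are instances of phenomena found by \citet{Green1977} and \citet{BreonDrish2015}, and we include the proofs because they must rule out irregular equilibria as well.

There is one asset with payoff $\theta$, which has distribution $\pi$. All traders have $u(w)=-e^{-w}$ and observe $\theta$ plus a standard normal error. Supply is independent of $\theta$ and is an equal mixture of normal distributions with means $\pm3$ and variance one. Its density $n(z)$ is proportional to $e^{-z^2/2}\cosh(3z)$. Let $y=\theta-z$.

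Consider any equilibrium. At the price $p$, a trader with signal $s$ minimizes
\[\int\exp\big((s-x)(\theta-p)-\theta^2/2\big)\dd\mu_p.\]
Call $p$ \emph{exceptional} if $\mu_p$ is concentrated on $\theta=p$. At any other price, the integral is strictly convex in $s-x$. So optimal demand has the form $s-g(p)$, and market clearing says that $y=g(p)$. On the event that the price is exceptional, $P=\theta$ almost surely, and \eqref{clear} makes $z$ a function of $\theta$. This event is therefore null, and $y=g(P)$ almost surely.

Suppose that $P$ is also almost surely a function of $y$. Then the price carries the same information as $y$, and the first order condition gives $P=\Pi(y)$ almost surely, where
\[\Pi(y)=\frac{\int\theta\,e^{y\theta-\theta^2/2}\,n(\theta-y)\,\pi(\mathrm d\theta)}{\int e^{y\theta-\theta^2/2}\,n(\theta-y)\,\pi(\mathrm d\theta)}.\]
Hence $g(\Pi(y))=y$ for almost every $y$. This is impossible if $\Pi$ maps two disjoint intervals diffeomorphically onto the same interval.

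\begin{proposition}
If $\pi$ is uniform on $\{0,1\}$, there is no equilibrium.
\end{proposition}
\begin{proof}
Here the state space is $\{0,1\}\times\R$. If a belief is concentrated on one payoff and the price differs from that payoff, there is no optimal demand. So almost every belief gives positive probability to both payoffs. Since the price reveals $y$, the belief gives positive probability to each of the two states $(0,-y)$ and $(1,1-y)$. Both states then have the same price, and $P$ is almost surely a function of $y$. But
\[\log\frac{\Pi(y)}{1-\Pi(y)}=2y-1+\log\cosh(3-3y)-\log\cosh(3y).\]
This smooth function tends to $\pm\infty$ as $y\to\pm\infty$ and has derivative $2-6\tanh(3/2)<0$ at $y=1/2$. A regular value close to its value at $1/2$ is thus attained with both signs of the derivative, and we get two intervals as above.
\end{proof}

In terms of Theorem \ref{pooling}, each state has only one possible partner in this economy, so no nonzero measure on pools is diffuse.

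\section{Example: A market without continuous equilibria}

We keep the economy of Section \ref{binary}, but now let $\pi$ be standard normal and $\Omega=\R^2$. Theorem \ref{main} applies, so there is an equilibrium that clears everywhere.

\begin{proposition}
No equilibrium that clears everywhere has a continuous price function. No equilibrium has a demand function that is strictly decreasing in the price.
\end{proposition}
\begin{proof}
Completing the square gives $\Pi(y)=2y/3-\tanh y$, so $\Pi'(0)<0$ while $\Pi(y)\to\pm\infty$ as $y\to\pm\infty$. As before, it suffices to show that $P$ would be a function of $y$. If demand is strictly decreasing, then $g$ is strictly increasing, and this follows from $y=g(P)$.

Now let $P$ be continuous and clear everywhere. Its range is a nondegenerate interval. Each open subinterval has positive probability and thus contains a price that is not exceptional. If $p$ is such a price, the set $\{P=p\}$ separates the plane and lies in the line $\{y=g(p)\}$, so it is the whole line. If $P$ took two values on some line on which $y$ is constant, it would take such a price $p$ between them on that line. The line would then be $\{P=p\}$, a contradiction.
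\end{proof}

\section{Discussion}

We have shown that wealth effects and non-Gaussian distributions do not prevent the existence of a noisy rational expectations equilibrium, and that no theorem of the same scope holds for continuous price functions or for strictly decreasing demand. We have not shown that a continuous equilibrium exists under stronger conditions, such as log-concave noise. That question remains open for markets with dispersed signals and wealth effects. We also do not treat position limits or private signals about the supply.

Noise is usually introduced to keep prices from revealing too much. Theorem \ref{main} shows that noise alone puts no positive lower bound on the pricing error in any of the economies it covers. The loss of those who supply the assets is at most $\epsilon|z|$. Predictions about how informative prices are thus depend on a selection among equilibria, as \citet{PV2016} observed in the CARA-normal case. The uniqueness results there and in \citet{BreonDrish2015} require continuous price functions, so they do not conflict with ours.

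One may want the price to depend only on information that is present in the market. If distinct fundamentals give rise to distinct population distributions of types, our equilibria have this property, since the state is then a function of that distribution and the supply. We do not claim that a trading mechanism or a learning process would lead to them.

\section{Appendix 1: Local families of pools}

Both existence theorems verify the hypothesis of Theorem \ref{pooling} by the same change of variables.

A \emph{chart} consists of closed balls $A\subseteq\R^d$ and $B\subseteq\R^L$, a compact set $\Xi$ with a probability measure $\gamma$, a continuously differentiable function $\Phi:A\times B\to\R^L$, and, for each small $h>0$, a family of pools indexed by $(a,y,\xi)\in A\times B\times\Xi$. The states of these pools have the form
\[\omega_i=\big(a+he_i(\xi),\,Z_i^h(a,y,\xi)\big),\]
with $e_i$ bounded and $Z_i^h$ continuously differentiable in $y$. We require the following.
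\begin{enumerate}
\item There is an invertible matrix $M$ with $\|M^{-1}D_y\Phi-I\|\leq1/4$ on $A\times B$.
\item As $h\to0$, we have $Z_i^h\to\Phi$ and $D_yZ_i^h\to D_y\Phi$ uniformly, and the weights $\lambda_i^h$ converge uniformly to functions $\lambda_i(\xi)$ of $\xi$ alone.
\item For small $h$, the measure $\Leb\otimes\Leb\otimes\gamma$ on $A\times B\times\Xi$ is diffuse.
\end{enumerate}
The \emph{domain} of the chart is the interior of $\{(a,\Phi(a,y))\mid(a,y)\in A\times B\}$. Conditions 1 and 2 and the convexity of $B$ imply that $y\mapsto\Phi$ and, for small $h$, $y\mapsto Z_i^h$ are injective with invertible derivatives.

\begin{lemma}\label{charts}
Suppose that the domains of countably many charts cover $\rho$-almost all states and that all their weights are at least $\eta>0$. Let $K$ be the disjoint union of their families over all sufficiently small $h\in\{1,1/2,1/3,\ldots\}$, where the bound on $h$ may depend on the chart. Then $K$ satisfies the hypothesis of Theorem \ref{pooling}. The approximating measures can be taken absolutely continuous with respect to $\Leb\otimes\Leb\otimes\gamma$ on each of these families.
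\end{lemma}
\begin{proof}
A measure $r\leq\rho$ has a density, so it is a limit in total variation of measures $\varphi\cdot\Leb$ with $\varphi\geq0$ continuous and compactly supported in the union of the domains. Using a partition of unity, we may assume that $\varphi$ is supported in the domain of one chart. Let $Q_h$ have density
\[\varphi\big(a,\Phi(a,y)\big)\,\big|\det D_y\Phi(a,y)\big|\]
with respect to $\Leb\otimes\Leb\otimes\gamma$ on the family with index $h$. It is diffuse and has total mass $\int\varphi$.

Fix $i$ and $\xi$. By Fubini's theorem and the change of variables formula in $y$, the map $(a,y)\mapsto\omega_i$ carries the density $\varphi(\omega_i)|\det D_yZ_i^h|$ on $A\times B$ to a measure that is at most $\varphi\cdot\Leb$. Since $\varphi$ is uniformly continuous,
\[\lambda_i^h\,\varphi(a,\Phi)\,|\det D_y\Phi|-\lambda_i(\xi)\,\varphi(\omega_i)\,|\det D_yZ_i^h|\to0\]
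uniformly. We sum over $i$, use $\sum_i\lambda_i(\xi)=1$, and integrate over $\xi$. It follows that $\Lambda(Q_h)$ is within $o(1)$ in total variation of a measure that is at most $\varphi\cdot\Leb$. Since $\Lambda(Q_h)$ and $\varphi\cdot\Leb$ have the same mass, $\|\Lambda(Q_h)-\varphi\cdot\Leb\|\to0$.
\end{proof}

\section{Appendix 2: Proofs}

\begin{proof}[Proof of Lemma \ref{toeq}]
The states and the prices of the pools in $K_0$ form Borel sets, and on each of them the pool is a Borel function. The first set has $\rho$-measure one because $\Lambda(Q)=\rho$. Define $P$ and $\mu$ on these sets as in the statement, let $X(t,p(k))=x(t,k)$, and extend all three by constants. For bounded $F$,
\[\int F(\omega,P(\omega))\dd\rho=\int\sum_i\lambda_i(k)F\big(\omega_i(k),p(k)\big)\dd Q=\iint F(\omega,p)\,\mu_p(\mathrm d\omega)\dd(p_\#Q).\]
So $P$ has distribution $p_\#Q$, and $\mu$ is a regular conditional distribution given $P$. Conditions \eqref{opt} and \eqref{clear} hold at each state of each pool in $K_0$ by the definition of a pool.
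\end{proof}

Two lemmas prepare the proof of Theorem \ref{pooling}. The first removes excess load and fills in missing load.

\begin{lemma}\label{trim}
For all finite measures $Q$ on $K$ and $r$ on $\Omega$, there is a measure $Q'\leq Q$ with $\Lambda(Q')\leq r$ and
\[\|Q-Q'\|\leq\eta^{-1}\big\|(\Lambda(Q)-r)^+\big\|.\]
Under the hypothesis of Theorem \ref{pooling}, every measure $r$ with $0\leq r\leq\rho$ is the load of a diffuse measure.
\end{lemma}
\begin{proof}
Write the minimum of $\Lambda(Q)$ and $r$ as $g\cdot\Lambda(Q)$ with $0\leq g\leq1$, and let $Q'=\big(\min_ig(\omega_i)\big)\cdot Q$. Then $\Lambda(Q')\leq g\cdot\Lambda(Q)\leq r$, and
\[\|Q-Q'\|\leq\eta^{-1}\int\sum_i\lambda_i\big(1-g(\omega_i)\big)\dd Q=\eta^{-1}\int(1-g)\dd\Lambda(Q),\]
which is the stated bound. For the second part, apply the first to a diffuse measure whose load is close to $r$. This gives a diffuse $Q_1$ with $\Lambda(Q_1)\leq r$ and $\|r-\Lambda(Q_1)\|\leq\|r\|/2$. Repeat with $r-\Lambda(Q_1)$ in place of $r$, and so on. The sum of the resulting measures is diffuse and has load $r$.
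\end{proof}

The second lemma makes both the price and each state reveal the cell of a given finite partition of $K$.

\begin{lemma}\label{sharpen}
Let $Q$ be diffuse with load $\rho$, let $K_1,\ldots,K_m$ partition $K$, and let $\delta>0$. There is a diffuse measure $Q'$ with
\[\Lambda(Q')\leq\rho\quad\text{and}\quad\sum_b|Q'(K_b)-Q(K_b)|<\delta,\]
and there are functions $\chi:\R^L\to\{1,\ldots,m\}$ and $\psi:\Omega\to\{1,\ldots,m\}\times\{1,\ldots,N\}$, such that for every $b$ and $Q'$-almost every $k\in K_b$,
\begin{equation}\label{labels}
\chi(p(k))=b\quad\text{and}\quad\psi(\omega_i(k))=(b,i)\text{ for all }i.
\end{equation}
\end{lemma}
\begin{proof}
Let $Q^{b,i}=\lambda_i1_{K_b}\cdot Q$, and let $r_{b,i}$ be a density of $(\omega_i)_\#Q^{b,i}$ with respect to $\rho$. Choose these densities so that they sum to one at every $\omega$, and split $[0,1)$ into consecutive intervals $J_{b,i}(\omega)$ of lengths $r_{b,i}(\omega)$. For $Q$-almost every $k\in K_b$, the $N$ numbers $r_{b,i}(\omega_i(k))$ are positive. Fix $\zeta>0$ so small that the set $K'$ of pools for which they are all at least $\zeta$ satisfies $Q(K\setminus K')<\delta/3$.

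Take refining sequences of finite partitions of $\Omega$ and of $\R^L$ that separate points. Given $n$, attach a uniformly distributed number in $[0,1)$ to each cell of the $n$th partition of $\Omega$, and a uniformly distributed label in $\{1,\ldots,m\}$ to each cell of the $n$th partition of $\R^L$, all independently. Let $\chi(p)$ be the label of the cell containing $p$. Let $\psi(\omega)=(b,i)$ if the number of the cell containing $\omega$ lies in $J_{b,i}(\omega)$. For $k\in K_b\cap K'$, put
\[Y_0(k)=m\,1_{\{\chi(p(k))=b\}},\qquad Y_i(k)=\frac{1_{\{\psi(\omega_i(k))=(b,i)\}}}{r_{b,i}(\omega_i(k))}\quad(1\leq i\leq N).\]
These random variables have mean one and are bounded by $\max\{m,1/\zeta\}$. Each depends on a single cell, and variables that depend on distinct cells are independent. Define the random measure
\[Q_n=1_{K'}Y_0Y_1\cdots Y_N\cdot Q.\]
Every realization of $Q_n$ is diffuse and satisfies \eqref{labels}.

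We first consider the masses $Q_n(K_b)$. Since $Q$ is diffuse, $Q\otimes Q$-almost every pair $(k,k')$ has two distinct prices and $2N$ distinct states. For such a pair in $K'\times K'$ and for large $n$, the variables $Y_j(k)$ and $Y_j(k')$, $0\leq j\leq N$, are therefore independent. By dominated convergence, the first two moments of $Q_n(K_b)$ converge to $Q(K_b\cap K')$ and its square. So $Q_n(K_b)\to Q(K_b\cap K')$ in mean square.

We next consider the load. Let $Q^{b,i}_\omega$ be the conditional distribution of $k$ given $\omega_i=\omega$ under $Q^{b,i}$, and let
\[H_{b,i}(\omega)=\int_{K'}\prod_{j\in\{0,\ldots,N\}\setminus\{i\}}Y_j\dd Q^{b,i}_\omega\]
where $r_{b,i}(\omega)>0$. The omitted factor $Y_i$ is constant on $K_b\cap K'\cap\{\omega_i=\omega\}$, and its denominator is the density of $(\omega_i)_\#Q^{b,i}$. So $\Lambda(Q_n)$ has density $H_{\psi(\omega)}(\omega)$ with respect to $\rho$, and
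\begin{equation}\label{excess}
\big\|(\Lambda(Q_n)-\rho)^+\big\|\leq\sum_{b,i}\int_{\{r_{b,i}>0\}}(H_{b,i}-1)^+\dd\rho.
\end{equation}
The measure $Q^{b,i}$ is diffuse. So for $\rho$-almost every $\omega$ with $r_{b,i}(\omega)>0$, two independent draws from $Q^{b,i}_\omega$ almost surely have distinct prices, and their $2(N-1)$ states with indices other than $i$ are distinct. The same moment calculation shows that $H_{b,i}(\omega)\to Q^{b,i}_\omega(K')\leq1$ in mean square. Since the $H_{b,i}$ are bounded uniformly in $n$, the expectation of the right side of \eqref{excess} tends to zero.

For large $n$, some realization of $Q_n$ thus satisfies both
\[\sum_b|Q_n(K_b)-Q(K_b\cap K')|<\delta/3\quad\text{and}\quad\big\|(\Lambda(Q_n)-\rho)^+\big\|<\eta\delta/3.\]
We obtain $Q'$ by applying the first part of Lemma \ref{trim} to this realization and $\rho$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pooling}]
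Fix a Borel injection $\iota:K\to[0,1]$, and give $K$ a Polish topology under which $\iota$, $p$, and all $\omega_i$ and $\lambda_i$ are continuous. Let $\mathcal Q$ be the closure in $\Delta(K)$ of the set of diffuse measures with load $\rho$. It is nonempty by Lemma \ref{trim}, and it is a Polish space. Since $\Lambda$ is weakly continuous, every element of $\mathcal Q$ has load $\rho$. Define
\[D(Q)=\inf_\alpha\int|\iota-\alpha\circ p|\dd Q+\inf_\beta\sum_{i=1}^N\int|\iota+2i-\beta\circ\omega_i|\dd Q,\]
where $\alpha$ and $\beta$ range over the bounded continuous real functions on $\R^L$ and $\Omega$. As an infimum of continuous functions, $D$ is upper semicontinuous. The infima do not change if we allow bounded Borel functions, because bounded continuous functions are dense in $L^1$ of a finite Borel measure on a metric space.

We claim that the open set $\{D<1/n\}$ is dense in $\mathcal Q$. Take a diffuse $Q$ with load $\rho$, finitely many bounded continuous test functions on $K$, and $\delta>0$. Partition $K$ into nonempty sets $K_1,\ldots,K_m$ on each of which $\iota$ and the test functions vary by less than $\delta$. Let $Q'$, $\chi$, and $\psi$ be given by Lemma \ref{sharpen}. By Lemma \ref{trim}, there is a diffuse $Q''$ with load $\rho-\Lambda(Q')$, and its mass is less than $\delta$. Then $Q'+Q''$ belongs to $\mathcal Q$, and the integrals of the test functions under $Q'+Q''$ and under $Q$ differ by $O(\delta)$. Pick $\iota_b\in\iota(K_b)$, let $\alpha=\iota_b$ where $\chi=b$, and let $\beta=\iota_b+2i$ where $\psi=(b,i)$. By \eqref{labels}, $D(Q'+Q'')=O(\delta)$. The implied constants depend only on $N$ and the bounds of the test functions, so the claim follows.

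By Baire's theorem, some $Q\in\mathcal Q$ has $D(Q)=0$. Taking almost surely convergent subsequences of minimizing sequences, we find Borel functions $\alpha$ and $\beta$ such that
\[K_0=\big\{k\mid\alpha(p(k))=\iota(k)\text{ and }\beta(\omega_i(k))=\iota(k)+2i\text{ for all }i\big\}\]
has $Q$-measure one. On $K_0$, the price determines $k$, and the state $\omega_i(k)$ determines both $k$ and $i$. So $K_0$ is separated.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $N=L+1$. We construct a chart around each state, apply Theorem \ref{pooling}, and finally deal with the null set of states that are left over.

\emph{The pools.} Fix $\bar\omega=(\bar\theta,\bar z)\in\Omega$, and let $O$ be an open ball around $\bar\theta$ as in (ii). The number $\bar\tau=\int T_c(0)\dd\nu$ is positive and finite. Choose closed balls $A\subseteq O$ around $\bar\theta$ and $B$ around $\bar z/\bar\tau$ with $A\times\bar\tau B\subseteq\Omega$. Let $e^*=(e_1^*,\ldots,e_N^*)$ list the vertices of a regular simplex centered at the origin of $\R^L$. Let $\Xi$ be a closed ball around $e^*$ in $(\R^L)^N$, and let $\gamma$ be uniform on $\Xi$. We take $\Xi$ so small that every $e\in\Xi$ is affinely independent and the barycentric coordinates $q_i=q_i(e)$ of the origin exceed $1/(2N)$. Thus $\sum_iq_i=1$ and $\sum_iq_ie_i=0$.

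For $(p,y,e)\in A\times B\times\Xi$ and small $h\leq1$, let the price be $p$ and put
\[\theta_i=p+he_i,\qquad\lambda_i^h=\frac{q_i\exp(hy\cdot e_i)}{\sum_jq_j\exp(hy\cdot e_j)}.\]
For small $h$, we have $\theta_i\in O$, $|\theta_i-p|<\epsilon$, and $\lambda^h_i\geq1/(2N)$. The weights converge uniformly to $q_i(e)$.

Fix a type $t=(c,s)$. By (i), the function
\[G(w)=\log u_c'(0)-\log u_c'(w)=\int_0^w\frac{\mathrm dv}{T_c(v)}\]
is an increasing diffeomorphism from $(-W_c,\infty)$ onto $\R$. Let
\[b_i=hy\cdot e_i+\log f(t|\theta_i)-\log f(t|p).\]
There is a unique number $\beta$ such that the numbers $w_i=G^{-1}(b_i-\beta)$ satisfy $\sum_iq_iw_i=0$, and it lies between $\min_ib_i$ and $\max_ib_i$. The map $x\mapsto(hx\cdot e_i)_i$ is a linear bijection from $\R^L$ onto $\{w\mid\sum_iq_iw_i=0\}$. So there is a unique $x=x(t)$ with $x\cdot(\theta_i-p)=w_i$ for all $i$. By construction, $\lambda^h_if(t|\theta_i)u_c'(w_i)$ is proportional to $q_i$, so
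\[\sum_i\lambda^h_if(t|\theta_i)u_c'(w_i)\,e_i=0.\]
This is the first order condition, and $x(t)$ is optimal by concavity. It is Borel in $t$, continuous in $(p,y,e)$, and continuously differentiable in $y$. We let $Z_i^h=\int x(t)f(t|\theta_i)\dd t$.

\emph{Bounds.} Below, $C_1,C_2,\ldots$ are constants that do not depend on $t$, $h$, or $(p,y,e)$. By the mean value theorem,
\[|G(w_i)|=|b_i-\beta|\leq C_1h(1+\sigma(t)).\]
If $w_i\leq0$, then $|w_i|\leq\tau_c|G(w_i)|$ by (i). If $w_i>0$, then $q_iw_i\leq\max_j(-w_j)$. Hence $|w_i|\leq C_2h\tau_c(1+\sigma(t))$ for all $i$, and (i) gives $T_c(w_i)\leq C_3\tau_c(1+\sigma(t))$. Differentiating $G(w_i)=b_i-\beta$ and $\sum_iq_iw_i=0$ in $y$ yields
\begin{equation}\label{deriv}
\frac1h\nabla_yw_i=T_c(w_i)\bigg(e_i-\frac{\sum_jq_jT_c(w_j)e_j}{\sum_jq_jT_c(w_j)}\bigg).
\end{equation}
Consequently,
\[|x(t)|+\|D_yx(t)\|\leq C_4\tau_c(1+\sigma(t)).\]
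By (ii), $Z_i^h$ is well defined and continuously differentiable in $y$, and we may differentiate and take limits under the integral.

\emph{Limits.} Let $h\to0$ along a sequence on which $(p,y,e)$ converges, and use the same letters for the limit. For fixed $t$, we have $w_i=O(h)$, so $G(w_i)=w_i/T_c(0)+o(h)$. Also,
\[b_i=h\big(y+\nabla\log f(t|p)\big)\cdot e_i+o(h).\]
Averaging $G(w_i)=b_i-\beta$ with the weights $q_i$ gives $\beta=o(h)$. Together with \eqref{deriv}, this shows that
\[x(t)\to T_c(0)\big(y+\nabla\log f(t|p)\big)\quad\text{and}\quad D_yx(t)\to T_c(0)I.\]
Now $\int T_c(0)f(t|p)\dd t=\bar\tau$ for all $p$, and differentiating this identity, as (ii) permits, gives $\int T_c(0)\nabla f(t|p)\dd t=0$. So $Z_i^h\to\bar\tau y$ and $D_yZ_i^h\to\bar\tau I$. The convergence is uniform because $A\times B\times\Xi$ is compact. In particular, $(\theta_i,Z_i^h)\in\Omega$ for small $h$, and we have defined pools.

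Conditions 1 and 2 for a chart hold with $a=p$ and $\Phi(p,y)=\bar\tau y$. The map $(p,e)\mapsto(p,\theta_1,\ldots,\theta_N)$ is a linear bijection, and $y\mapsto Z_i^h$ is a diffeomorphism onto its image. So under $\Leb\otimes\Leb\otimes\gamma$, the vector $(p,\theta_1,\ldots,\theta_N,z_i)$ has a density for each $i$. This gives condition 3.

\emph{Freedom of choice.} The chart has a further property. There are an open neighborhood $V$ of $\bar\omega$ within its domain and nonempty open sets $O_1,\ldots,O_N\subseteq\R^L$ such that the following holds. For all $\omega\in V$, $p\in O_1$, and $\theta_j\in O_j$, $2\leq j\leq N$, the chart contains a pool with first state $\omega$, price $p$, and other fundamentals $\theta_j$, and this pool depends on the data in a Borel way.

To see this, let $R$ be the radius of $B$. Fix one small $h\in\{1,1/2,\ldots\}$ for which $\bar\theta-he_1^*$ is interior to $A$, $|Z_1^h/\bar\tau-y|\leq R/2$, and $\|D_yZ_1^h/\bar\tau-I\|\leq1/2$. Let $\theta_1$ be close to $\bar\theta$, let $p$ be close to $\bar\theta-he_1^*$, and let $\theta_j$ be close to $\bar\theta+h(e_j^*-e_1^*)$. Then $p\in A$, and $e_i=(\theta_i-p)/h$ defines an element of $\Xi$. For $|z-\bar z|\leq\bar\tau R/2$, the map $y\mapsto y-(Z_1^h-z)/\bar\tau$ is a contraction of $B$ into itself. Its fixed point is Borel in the data and solves $Z_1^h=z$.

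\emph{Almost all states.} Choose countably many of these charts whose neighborhoods $V^n$ cover $\Omega$, and write $O_j^n$ for the associated open sets. Let $K$ be as in Lemma \ref{charts}, including for each chart the value of $h$ just fixed. Choose pairwise disjoint, uncountable, compact null sets $F_j^{\ell,n}\subseteq O_j^n$ for $\ell,n\geq1$ and $1\leq j\leq N$. This can be done one set at a time, since compact null sets are nowhere dense. Put $F_\ell=\bigcup_{n,j}F_j^{\ell,n}$ and $F=\bigcup_\ell F_\ell$.

The measures in Lemma \ref{charts} give no mass to pools whose price or one of whose fundamentals lies in the null set $F$. So Theorem \ref{pooling} applies to the family of all other pools in $K$. It gives a measure $Q$ with load $\rho$, concentrated on a separated set $K_0$ of pools whose prices and fundamentals avoid $F$.

\emph{The remaining states.} We enlarge $K_0$ in stages $\ell=1,2,\ldots$. At stage $\ell$, let $E_\ell$ be the set of states that are not yet in a pool and whose fundamental lies outside $\bigcup_{\ell'\geq\ell}F_{\ell'}$. Partition $E_\ell$ into sets $E_{\ell,n}\subseteq V^n$, and choose Borel injections $g_j^{\ell,n}:E_{\ell,n}\to F_j^{\ell,n}$. For each $\omega\in E_{\ell,n}$, add the pool with first state $\omega$, price $g_1^{\ell,n}(\omega)$, and other fundamentals $g_j^{\ell,n}(\omega)$, $2\leq j\leq N$.

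The new prices are distinct and have not been used before. The new partners of the states in $E_\ell$ are distinct and have their fundamentals in $F_\ell$. They are therefore not in $E_\ell$, and they have not been used before, because all states used before stage $\ell$ have fundamentals outside $\bigcup_{\ell'\geq\ell}F_{\ell'}$. So the enlarged set is again Borel and separated. A state with its fundamental outside $F$ is in a pool after stage $1$, and a state with its fundamental in $F_\ell$ is in a pool after stage $\ell+1$. The union over all stages is thus a separated set that carries $Q$ and whose pools exhaust $\Omega$. Lemma \ref{toeq} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{residual}]
The set of points $(\theta,\Phi(\theta,p))$ with $(\theta,p)$ regular and $D_p\Phi(\theta,p)$ singular is $\sigma$-compact. Each of its $\theta$-sections is null by Sard's theorem, so the set is $\rho$-null. For almost every state $(\bar\theta,\bar z)$, we can therefore choose a price $\bar p$ as in the statement for which $M=D_p\Phi(\bar\theta,\bar p)$ is invertible. If utilities depend on $(p,\theta)$ only through $\theta-p$, then $D_\theta\Phi=-M\neq0$ at $(\bar\theta,\bar p)$ automatically, which justifies the last sentence of the theorem.

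We construct a chart with $N=2$ around such a state. Choose $\bar e\in\R^d$ with $D_\theta\Phi(\bar\theta,\bar p)\bar e\neq0$, and take small closed balls $A$, $B$, and $E$ around $\bar\theta$, $\bar p$, and $\bar e$. We may assume that for all $(a,p,e)\in A\times B\times E$ the pair $(a,p)$ is regular, $(a,\Phi(a,p))\in\Omega$, $\|M^{-1}D_p\Phi(a,p)-I\|\leq1/4$, and $D_\theta\Phi(a,p)e\neq0$. By the inverse function theorem, the domain of the chart will contain $(\bar\theta,\bar z)$. Let $\gamma$ be uniform on $\Xi=E\times[1/4,3/4]$. The price $p$ plays the role of the variable $y$. For $(e,\lambda)\in\Xi$, let $\theta_1=a$ and $\theta_2=a+he$, with weights $1-\lambda$ and $\lambda$.

A trader who assigns probability $q$ to $\theta_2$ has the first order condition
\[(1-q)\nabla_xU_c(x,p,\theta_1)+q\nabla_xU_c(x,p,\theta_2)=0.\]
At $h=0$, this has the nondegenerate solution $\bar x_c(a,p)$ for every $q\in[0,1]$. By the implicit function theorem and compactness, it has for small $h$ a solution $x_c$ that is continuously differentiable in $(a,p,e,q,h)$ and equals $\bar x_c$ at $h=0$. The solution is optimal by concavity. As $h\to0$, we have $x_c\to\bar x_c$ and $D_px_c\to D_p\bar x_c$ uniformly. If $H$ denotes the Hessian of the trader's objective at $x_c$, then also
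\begin{equation}\label{response}
\frac1h\,\partial_qx_c=-H^{-1}\,\frac{\nabla_xU_c(x_c,p,\theta_2)-\nabla_xU_c(x_c,p,\theta_1)}{h}\to D_\theta\bar x_c(a,p)\,e
\end{equation}
uniformly.

Type $t$ has posterior $q_t=\lambda\ell_t/(\lambda\ell_t+1-\lambda)$, where $\ell_t=f(t|\theta_2)/f(t|\theta_1)$. Let $x(t)$ be $x_c$ evaluated at $q_t$, and let $Z_i^h=\int x(t)f(t|\theta_i)\dd t$. Since $q_t$ does not depend on $p$, we get $Z_i^h\to\Phi$ and $D_pZ_i^h\to D_p\Phi$ uniformly. So for small $h$ we have pools whose two states are less than $\epsilon$ apart, and conditions 1 and 2 for a chart hold.

It remains to verify condition 3. We have
\[0<\partial_\lambda q_t=\frac{\ell_t}{(\lambda\ell_t+1-\lambda)^2}\leq\frac{1}{4\lambda(1-\lambda)}\leq\frac43.\]
Along any sequence with $h\to0$ on which the other parameters converge, $\partial_\lambda q_t\to1$ for each $t$, and $f(\cdot|\theta_i)\to f(\cdot|a)$ in $L^1$ by Scheff\'e's lemma. With \eqref{response}, this shows that $h^{-1}\partial_\lambda Z_i^h\to D_\theta\Phi(a,p)e$ uniformly for $i=1,2$. So $\partial_\lambda Z_i^h$ vanishes nowhere when $h$ is small.

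Since $p\mapsto Z_i^h$ is a diffeomorphism onto its image, the vector $(\theta_1,\theta_2,\lambda,z_i)$ has a density under $\Leb\otimes\Leb\otimes\gamma$. Given $\omega_i$, the other state therefore has an atomless distribution. Given $(\theta_1,\theta_2,z_i)$, the weight $\lambda$ has a density. For each fixed price, the solutions $\lambda$ of $Z_i^h=z_i$ are isolated, so each price has conditional probability zero. The price is thus atomless given $(\theta_1,\theta_2,z_i)$, and hence also given $\omega_i$. This is condition 3.

The domains of countably many of these charts cover almost all states. The theorem now follows from Lemma \ref{charts}, Theorem \ref{pooling}, and Lemma \ref{toeq}.
\end{proof}

\small
\begin{thebibliography}{99}

\bibitem[Admati(1985)]{Admati1985}
Admati, A.~R. (1985). A noisy rational expectations equilibrium for multi-asset securities markets. \emph{Econometrica} 53, 629--657.

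\bibitem[Albagli et~al.(2024)Albagli, Hellwig, and Tsyvinski]{AHT2024}
Albagli, E., C. Hellwig, and A. Tsyvinski (2024). Information aggregation with asymmetric asset payoffs. \emph{Journal of Finance} 79, 2715--2758.

\bibitem[Allen(1981)]{Allen1981}
Allen, B. (1981). Generic existence of completely revealing equilibria for economies with uncertainty when prices convey information. \emph{Econometrica} 49, 1173--1199.

\bibitem[Allen(1985)]{Allen1985}
Allen, B. (1985). The existence of rational expectations equilibria in a large economy with noisy price observations. \emph{Journal of Mathematical Economics} 14, 67--103.

\bibitem[Anderson and Sonnenschein(1982)]{AS1982}
Anderson, R.~M. and H. Sonnenschein (1982). On the existence of rational expectations equilibrium. \emph{Journal of Economic Theory} 26, 261--278.

\bibitem[Aumann et~al.(1983)Aumann, Katznelson, Radner, Rosenthal, and Weiss]{AKRRW1983}
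Aumann, R.~J., Y. Katznelson, R. Radner, R.~W. Rosenthal, and B. Weiss (1983). Approximate purification of mixed strategies. \emph{Mathematics of Operations Research} 8, 327--341.

\bibitem[Avdis and Glebkin(2023)]{AG2023}
Avdis, E. and S. Glebkin (2023). CHILE. Working paper.

\bibitem[Balbus et~al.(2025)Balbus, Greinecker, Reffett, and Wo\'zny]{BGRW2025}
Balbus, \L., M. Greinecker, K. Reffett, and \L. Wo\'zny (2025). Interim correlated rationalizability in large games. arXiv preprint.

\bibitem[Barlevy and Veronesi(2003)]{BV2003}
Barlevy, G. and P. Veronesi (2003). Rational panics and stock market crashes. \emph{Journal of Economic Theory} 110, 234--263.

\bibitem[Bernardo and Judd(2000)]{BJ2000}
Bernardo, A.~E. and K.~L. Judd (2000). Asset market equilibrium with general tastes, returns, and informational asymmetries. \emph{Journal of Financial Markets} 3, 17--43.

\bibitem[Breon-Drish(2015)]{BreonDrish2015}
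Breon-Drish, B. (2015). On existence and uniqueness of equilibrium in a class of noisy rational expectations models. \emph{Review of Economic Studies} 82, 868--921.

\bibitem[Breugem(2026)]{Breugem2026}
Breugem, M. (2026). On the possibility of informationally inefficient markets without noise. arXiv:2605.09136.

\bibitem[Cellina(1980)]{Cellina1980}
Cellina, A. (1980). On the differential inclusion $x'\in[-1,+1]$. \emph{Atti della Accademia Nazionale dei Lincei, Rendiconti} 69, 1--6.

\bibitem[Chabakauri et~al.(2022)Chabakauri, Yuan, and Zachariadis]{CYZ2022}
Chabakauri, G., K. Yuan, and K.~E. Zachariadis (2022). Multi-asset noisy rational expectations equilibrium with contingent claims. \emph{Review of Economic Studies} 89, 2445--2490.

\bibitem[Dutta and Morris(1997)]{DM1997}
Dutta, J. and S. Morris (1997). The revelation of information and self-fulfilling beliefs. \emph{Journal of Economic Theory} 73, 231--244.

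\bibitem[Green(1977)]{Green1977}
Green, J. (1977). The non-existence of informational equilibria. \emph{Review of Economic Studies} 44, 451--463.

\bibitem[Grossman and Stiglitz(1980)]{GS1980}
Grossman, S.~J. and J.~E. Stiglitz (1980). On the impossibility of informationally efficient markets. \emph{American Economic Review} 70, 393--408.

\bibitem[Hellwig(1980)]{Hellwig1980}
Hellwig, M.~F. (1980). On the aggregation of information in competitive markets. \emph{Journal of Economic Theory} 22, 477--498.

\bibitem[Jordan(1982)]{Jordan1982}
Jordan, J.~S. (1982). The generic existence of rational expectations equilibrium in the higher dimensional case. \emph{Journal of Economic Theory} 26, 224--243.

\bibitem[Kechris(1995)]{Kechris1995}
Kechris, A.~S. (1995). \emph{Classical Descriptive Set Theory}. Springer.

\bibitem[Kreps(1977)]{Kreps1977}
Kreps, D.~M. (1977). A note on ``fulfilled expectations'' equilibria. \emph{Journal of Economic Theory} 14, 32--43.

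\bibitem[Malamud(2015)]{Malamud2015}
Malamud, S. (2015). Noisy Arrow-Debreu equilibria. Working paper.

\bibitem[Mas-Colell(1984)]{MasColell1984}
Mas-Colell, A. (1984). On a theorem of Schmeidler. \emph{Journal of Mathematical Economics} 13, 201--206.

\bibitem[P\'alv\"olgyi and Venter(2016)]{PV2016}
P\'alv\"olgyi, D. and G. Venter (2016). Multiple equilibria in noisy rational expectations economies. Working paper.

\bibitem[Peress(2004)]{Peress2004}
Peress, J. (2004). Wealth, information acquisition, and portfolio choice. \emph{Review of Financial Studies} 17, 879--914.

\bibitem[Pippenger and Spencer(1989)]{PS1989}
Pippenger, N. and J. Spencer (1989). Asymptotic behavior of the chromatic index for hypergraphs. \emph{Journal of Combinatorial Theory, Series A} 51, 24--42.

\bibitem[Radner(1979)]{Radner1979}
Radner, R. (1979). Rational expectations equilibrium: Generic existence and the information revealed by prices. \emph{Econometrica} 47, 655--678.

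\bibitem[Sonntag(2026)]{Sonntag2026}
Sonntag, S. (2026). The price of being right: A quantitative theory of the limits of market efficiency. arXiv:2612.40434.

\end{thebibliography}

\end{document}
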